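\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\rc}{\operatorname{rc}}
\newcommand{\RC}{\operatorname{RC}}
\newcommand{\lk}{\operatorname{lk}}

\begin{document}

\title{Sharp bounds on the refinement complexity of embeddings in $\R^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how many simplices are needed to PL embed in $\R^d$ an embeddable $n$-complex with $N$ simplices. For $d=2n\geq 6$, Freedman and Krushkal placed the worst case between $e^{cN}$ and $e^{N^{4+\epsilon}}$. We show that it is $e^{\Theta(N^2)}$, and that the same is true throughout the metastable range $3(n+1)/2\leq d\leq 2n$. Outside this range, for all $d\geq 5$, we prove a doubly exponential lower bound and reduce Hilbert's tenth problem over $\Q$ to the embedding problem. Given the recently announced negative solution of that problem, no recursive bound exists there and embeddability is undecidable.
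\end{abstract}

\maketitle

\section{Introduction.}

All complexes in this paper are finite and simplicial, and an $n$-complex is one of dimension at most $n$. When $d>2n$, a generic linear map embeds every $n$-complex in $\R^d$. For smaller $d$ a complex may embed only after subdivision, and Freedman and Krushkal \cite{FK} introduced the following measure of how much subdivision is required.

\begin{definition}
The {\em refinement complexity} $\rc(K,d)$ is the least number of simplices in a subdivision of $K$ that embeds linearly in $\R^d$. Let $\RC_{n,d}(N)$ be the largest finite value of $\rc(K,d)$ among $n$-complexes with at most $N$ simplices.
\end{definition}

The main results of \cite{FK} give
$$e^{cN}\leq \RC_{n,2n}(N)= O(e^{N^{4+\epsilon}}),\qquad n\geq 3.$$
Their lower bound also holds for $n=2$ and for all $4\leq d<2n$. In the {\em metastable range} $2d\geq 3(n+1)$ embeddability is decidable \cite{We,CKV}, so $\RC_{n,d}$ has some recursive bound. For $d\geq5$ and $n\geq d-1$ it has none \cite{MTW}. Later work has treated collapsible complexes and prescribed isotopy classes \cite{AB}, and thickness in the presence of higher order linking \cite{KKM}. We know of no improvement of the two bounds above, and of no explicit upper bound for $d<2n$.

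Our first theorem gives the order of $\log\RC_{n,d}$ in the whole metastable range. All constants in the paper depend only on $n$ and $d$.

\begin{theorem}\label{main}\sl
Let $3(n+1)/2\leq d\leq 2n$. There are constants $c,C>0$ such that
\begin{enumerate}
\item every $n$-complex $K$ with $N$ simplices that embeds topologically in $\R^d$ satisfies $\rc(K,d)\leq e^{CN^2}$;
\item $\RC_{n,d}(N)\geq e^{cN^2}$ for all large $N$.
\end{enumerate}
For $d=2n$ the complexes giving (2) have a bounded number of simplices at each vertex.
\end{theorem}

The same rate governs two metric quantities. Give $K$ the Euclidean metric of its barycentric coordinates. Its {\em bi-Lipschitz distortion} is the infimum of $\operatorname{Lip}(f)\operatorname{Lip}(f^{-1})$ over embeddings $f\colon K\to\R^d$. Following \cite{GG}, its {\em PL thickness} is the supremum, over linear embeddings of subdivisions of $K$ in the unit ball, of the least distance between disjoint simplices of the subdivision.

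\begin{corollary}\label{metric}\sl
Let $3(n+1)/2\leq d\leq 2n$. Among $n$-complexes with at most $N$ simplices that embed in $\R^d$, the largest bi-Lipschitz distortion is $e^{\Theta(N^2)}$ and the smallest PL thickness is $e^{-\Theta(N^2)}$.
\end{corollary}

For $d\geq 5$ the range of dimensions in theorem \ref{main} cannot be enlarged.

\begin{theorem}\label{outside}\sl
Let $d\geq 5$ and $2d<3(n+1)$.
\begin{enumerate}
\item $\RC_{n,d}(N)\geq e^{e^{cN}}$ for some $c>0$ and all large $N$.
\item There is an algorithm that turns an integer polynomial into an $n$-complex which PL embeds in $\R^d$ if and only if the polynomial has a rational zero.
\item If $\RC_{n,d}$ is bounded by a recursive function, then the existence of a rational zero of an integer polynomial is decidable.
\end{enumerate}
\end{theorem}

A 2026 preprint of OpenAI \cite{OAI} states that no algorithm decides whether an integer polynomial has a rational zero. We have not checked its proof, and we use it only for the next statement.

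\begin{corollary}[assuming \cite{OAI}]\label{undec}\sl
For $d\geq 5$ and $2d<3(n+1)$ the function $\RC_{n,d}$ has no recursive upper bound, and PL embeddability of $n$-complexes in $\R^d$ is undecidable.
\end{corollary}

Undecidability for $8\leq d\leq(3n+1)/2$ was announced by Filakovsk\'y, Wagner and Zhechev \cite{FWZ}. Skopenkov \cite{Sk} found a gap in the proof and restated the result as a conjecture: a linking number that had to be $\pm1$ is only known to be odd. Karasev and Skopenkov \cite{KS} indicated how some cases would follow from a Diophantine conjecture together with a realization statement for odd linking numbers. Our proof of theorem \ref{outside}, in section \ref{sec:outside}, follows the plan of \cite{FWZ}. It combines the linked spheres of Segal and Spie\.z \cite{SS} with a topological encoding of quadratic equations, an idea of \cite{CKMVW}. We take ratios of linking numbers as the unknowns, so we need only that certain linking numbers are non-zero.

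Section \ref{sec:HW} proves the Haefliger--Weber embedding theorem \cite{We} with polynomial bounds. The method is the removal of singularities of Gromov and Eliashberg, which is known to give Haefliger's theorem for smooth manifolds \cite[\S2.1.1]{Gr}, \cite{Sz}. We adapt it to polyhedra. Section \ref{sec:upper} deduces the upper bound, using a theorem on Lipschitz homotopies from \cite{CDMW}. The lower bound, in section \ref{sec:lower}, starts from the mapping telescope of \cite{FK}, which multiplies a linking number by $2^k$ using $O(k)$ simplices. The new point is that a single telescope can be used $k$ times. The dimensions $d\leq4$ are not settled here; see the end of that section.

\section{Non-recursive complexity outside the metastable range.}\label{sec:outside}

Both of our lower bounds use the following complex. Let $1\leq l\leq q$ and $d=l+q+1$. The complex $Y=Y_{l,q}$ has vertices $0,\dots,d+2$. It consists of the simplices of dimension at most $l+1$ that contain $0$ and those of dimension at most $q$ that do not. Put
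$$T=[0,\dots,l+1],\quad S=\partial[l+2,\dots,d+2],\quad \tau=[l+3,\dots,d+2]\subset S,$$
and $Y^\circ=Y\smallsetminus\operatorname{int}T$.

\begin{lemma}[{\cite[Lemmas 1.1, 1.4]{SS}, see also \cite{KS}}]\label{SS}\sl
(a) In every embedding of $Y^\circ$ in $\R^d$, the linking number of $\partial T$ and $S$ is odd.

(b) If $l<q$, there is a linear map $Y\to\R^d$ with exactly one double point, a transverse intersection of the interiors of $T$ and $\tau$.
\end{lemma}

Part (a) is stated in these references for PL maps under which disjoint simplices remain disjoint, and follows for topological embeddings by approximation. Here is a linear map for (b). Send $1,\dots,d+1$ to the vertices of a $d$-simplex, and send $0$ and $d+2$ to interior points with barycentric coordinates $(a_i)$ and $(b_i)$, where $a_i/b_i$ is strictly increasing. If the positive and negative parts of an affine dependence are both simplices of $Y$, they have the form $\{0\}\cup\{i:a_i<\lambda b_i\}$ and $\{d+2\}\cup\{i:a_i>\lambda b_i\}$. This forces $\lambda=a_{l+2}/b_{l+2}$, so they are the maximal simplices $T$ and $\tau$.

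If a subdivision of $K$ with $\nu$ simplices is linearly embedded in $\R^d$, then any disjoint spheres $\Sigma,\Sigma'\subset K$ that are subcomplexes, with dimensions adding up to $d-1$, satisfy
\begin{equation}\label{lkbound}
|\lk(\Sigma,\Sigma')|\leq\nu^2.
\end{equation}
Indeed, each simplex of a generic cone on $\Sigma$ meets each simplex of $\Sigma'$ at most once.

A {\em system} $E$ is a finite list of equations of the forms $x_i+x_j=x_k$ and $x_ix_j=x_k$, where $x_0=1$ and $x_1,x_2,\dots$ are unknowns. Let $|E|$ be the total number of equations and unknowns.

\begin{proposition}\label{reduction}\sl
Let $d\geq5$ and $2d<3(n+1)$. From a system $E$ one can compute an $n$-complex $K_E$ with $O(|E|)$ simplices such that
\begin{enumerate}
\item[(i)] if $E$ has an integer solution, then $K_E$ PL embeds in $\R^d$;
\item[(ii)] if $\rc(K_E,d)=\nu<\infty$, then $E$ has a rational solution whose numerators and denominators are at most $\nu^2$ in absolute value.
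\end{enumerate}
\end{proposition}

{\em Proof of theorem \ref{outside}.} The system $x_0+x_0=x_1$, $x_ix_i=x_{i+1}$ $(1\leq i<k)$ has a unique solution, which is integral and has $x_k=2^{2^{k-1}}$. This gives (1).

Given an integer polynomial $p(t_1,\dots,t_m)$ of degree $e$, consider the equations
$$v^e\,p(u_1/v,\dots,u_m/v)=0,\qquad v=1+w_1^2+w_2^2+w_3^2+w_4^2,$$
and write them as a system $E$ by naming intermediate results. If $p$ has a rational zero, then $E$ has an integer solution by the four squares theorem. Conversely, a rational solution of $E$ has $v\neq0$ and gives a rational zero of $p$. This proves (2). By (ii), a recursive bound on $\RC_{n,d}$ would reduce the question to a finite search, which proves (3). \qed

\medskip
{\em Proof of proposition \ref{reduction}.} Put
$$l=\lfloor (d-1)/3\rfloor,\quad l'=\max(l,2),\quad q=d-l-1,\quad q'=d-l'-1,$$
and $r=d-l-l'-1$. The hypotheses give
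$$l+l'\leq q\leq n,\qquad d>2(l+1),\qquad r\geq1,\qquad l'\leq q',$$
and $l'=q'$ only for $d=5$. We use three fixed building blocks, all of dimension at most $q$.

{\bf The polyhedron $D$.} Map two copies $Y_1,Y_2$ of $Y_{l,q}$ to $\R^d$ as in lemma \ref{SS}(b), with disjoint images. If $l=1$, push a finger of $\tau_1$ through $\tau_2$, away from the double points, so that they meet transversely in a $(d-4)$-sphere. Let $D\subset\R^d$ be the image. Let $A_0\subset T_1$ and $B_0\subset T_2$ be the boundaries of small discs around the two double points. We call these discs {\em petals}.

{\bf The polyhedron $\Gamma$.} This is a polyhedron in $\R^d$ containing an $l'$-sphere $Q$ and a disjoint $q'$-sphere $S'$, with two properties. First, $\lk(Q,S')$ is odd in every embedding of $\Gamma$ in $\R^d$. Second, $Q$ has a neighborhood $Q\times D^{q'+1}$ in $\R^d$ that meets $\Gamma$ in $Q\times(\text{a radius})$.

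If $l'<q'$, take the image of $Y_{l',q'}$ and remove a small open simplex of $T$ around the double point. Let $Q$ be the boundary of this simplex and let $S'=S$.

If $d=5$, note that $Y^\circ_{2,2}$ is the cone on $Y^\circ_{1,2}$ together with a triangle attached along the boundary of the missing triangle of $Y^\circ_{1,2}$. Place $Y_{1,2}^\circ$ linearly in $\R^4\times0$, the cone above it, and the triangle below it as a cone on its boundary. Add $S\times[-\epsilon,0]$, and put $Q=S\times\{-\epsilon\}$, $S'=\partial T$. In both cases the first property follows from lemma \ref{SS}(a).

{\bf The manifold $M$.} Let $M=(S^l\times S^{l'})\#(S^l\times S^{l'})$, and let $P_i\cong S^l$ and $Q_i\cong S^{l'}$ be the factors of the $i$-th summand. This is the double of the handlebody $(S^l\times D^{l'})\natural(S^l\times D^{l'})$, with $P_i$ the core spheres and $Q_i$ the doubled cocores. Sliding the second handle over the first takes the trivial framed attaching link to a trivial framed link. It therefore defines a PL self-homeomorphism of the handlebody which is the identity on the second handle. Its double $h\colon M\to M$ fixes $Q_2$, and on $\pi_l(M)$ it takes $P_1$ to $P_1$ and $P_2$ to $P_2+P_1$ (to $P_2P_1$ if $l=1$).

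{\bf The complex $K_E$.} We may assume that $E$ contains $x_ix_0=x_i$ for every unknown $x_i$. Start with $D$. For each $i\geq1$ attach two more petals, that is $(l+1)$-discs, by identifying their centers with new interior vertices of $\tau_1$ and of $\tau_2$ respectively, away from the intersections in $D$. Call their boundaries $A_i$ and $B_i$. To {\em impose} a relation $U+U'=U''$ among oriented $l$-spheres means to glue in a {\em pair of pants}, a three-holed $S^{l+1}$, with boundary $U+U'-U''$.

For each equation $x_i+x_j=x_k$ impose $A_i+A_j=A_k$. For each equation $x_ix_j=x_k$ take new copies of $M$ and $\Gamma$, identify $Q_2$ with $Q$, and impose
\begin{equation}\label{pants}
A_0+B_j=P_1,\qquad A_i+B_k=P_2.
\end{equation}
Fixed triangulations of the pieces give $O(|E|)$ simplices in total.

{\em Proof of (ii).} Suppose $K_E\subset\R^d$, and let $u_1,u_2$ be the linking numbers with the $q$-spheres $S_1\subset Y_1$ and $S_2\subset Y_2$. By lemma \ref{SS}(a), $u_1(A_0)$ and $u_2(B_0)$ are odd. The petals show that $u_2(A_i)=u_1(B_i)=0$ for all $i$.

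Consider the pieces belonging to an equation $x_ix_j=x_k$, and let $u'$ be the linking number with $S'$. For $a=1,2$, regard $u_a$ and $u'$ as cohomology classes of degrees $l$ and $l'$ on $S^d\smallsetminus(S_a\sqcup S')$. Their cup product lies in a group which is Alexander dual to $\widetilde H_r(S_a\sqcup S')$. This group is zero because $0<r<q'\leq q$. Evaluating on $M$, with suitable orientations of the $Q_i$, gives
$$u_a(P_1)\,u'(Q_1)+u_a(P_2)\,u'(Q_2)=0,\qquad a=1,2.$$
(When $l=l'$ there are further terms, containing $u'(P_1)$ or $u'(P_2)$. They vanish, since the pants and petals provide null-homologies of $P_1$ and $P_2$ that miss $S'$.) As $u'(Q_2)$ is odd, the determinant $u_1(P_1)u_2(P_2)-u_1(P_2)u_2(P_1)$ is zero. By (\ref{pants}),
\begin{equation}\label{det}
u_1(A_0)\,u_2(B_k)=u_1(A_i)\,u_2(B_j).
\end{equation}

Put $\xi_i=u_1(A_i)/u_1(A_0)$. For the equation $x_ix_0=x_i$, (\ref{det}) says that $\xi_i=u_2(B_i)/u_2(B_0)$. For a general product it then says that $\xi_i\xi_j=\xi_k$. The additive equations hold because of their pants. Thus $(\xi_i)$ solves $E$, and (\ref{lkbound}) bounds the numerators and denominators.

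{\em Proof of (i).} Let $(x_i)$ be an integer solution. Start with $D\subset\R^d$. Near the center of a new petal choose coordinates $\R^q\times\R^{l+1}$ in which $\tau_1$, or $\tau_2$, is $\R^q\times0$. Embed the petal as a small copy of the graph of a map $D^{l+1}\to\R^{l+1}$, where $D^{l+1}\subset\R^q$, which is the cone on a PL map $\partial D^{l+1}\to\R^{l+1}\smallsetminus0$ of degree $x_i$. Its boundary is then $x_i$ times a meridian. Put the copies of $\Gamma$ in disjoint small balls away from all this. Let $\Omega$ be the complement of $Y_1^\circ$, $Y_2^\circ$ and the copies of $\Gamma$.

There is a homomorphism $\phi\colon\Z^2\to\pi_l(\Omega)$ such that the meridians $A_0$ and $B_0$ are freely homotopic to $\phi(1,0)$ and $\phi(0,1)$. For $l\geq2$ this holds because $\pi_l$ is abelian. For $l=1$ it holds because the meridians at a point of $\tau_1\cap\tau_2$ are the factors of a torus in $\Omega$. Say that an $l$-sphere has {\em type} $(x,y)$ if it is freely homotopic in $\Omega$ to $\phi(x,y)$. Then $A_i$ has type $(x_i,0)$ and $B_i$ has type $(0,x_i)$.

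For each equation $x_ix_j=x_k$ choose an embedded $l$-sphere $P\subset\Omega$ of type $(1,x_j)$. By general position it misses everything placed so far, and it is unknotted in $\R^d$. Join thin product neighborhoods of $P$ and $Q$ by a thickened arc. The result is
$$U=V\times D^r,\qquad V=(S^l\times D^{l'+1})\,\natural\,(S^{l'}\times D^{l+1}).$$
Identify $\partial V$ with $M$ so that $P_1$ is parallel to $P$, the sphere $P_2$ bounds a disc in $V$, and $\Gamma\cap U\subset V\times0$ is a radial collar from $Q$ to $Q_2$. Embed the copy of $\Gamma$ in $K_E$ as $\Gamma\smallsetminus\operatorname{int}U$, and embed the copy of $M$ by
$$h^{x_i}\colon M\to M=\partial V\times0.$$
These agree on $Q_2$. In $V$ the images of $P_1$ and $P_2$ are homotopic to $P$ and to $x_i$ times $P$.

It remains to add the pants. Enlarge each $U$ by an outer collar, which $\Gamma$ crosses in $Q_2\times(\text{interval})$. Run annuli across this collar from the images of $P_1$ and $P_2$, moving the $D^r$-coordinate from $0$ to some $v\neq0$ along the way. Apart from their initial spheres they miss $\Gamma$. Since $V\times\{v\}\subset\Omega$, their far ends have types $(1,x_j)$ and $(x_i,x_k)$.

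The types of the boundary spheres of each pair of pants now add up correctly, so the rest of the pants can be mapped into $\Omega$. By general position they miss the spheres $P$ and the connecting arcs, and they miss $Q\subset\Gamma$. A radial push, which preserves the complement of $\Gamma$, therefore moves them out of the enlarged sets $U$. Finally, $d>2(l+1)$, so general position makes their interiors embedded and disjoint from one another, from the petals and from $T_1,T_2$. This is a PL embedding of $K_E$. \qed

\section{Embeddings from equivariant maps.}\label{sec:HW}

Let $K$ be an $n$-complex with $N$ simplices. Write $\iota(x,y)=(y,x)$, and let $\Delta\subset K\times K$ be the diagonal. An ordering of the vertices of $K$ gives the product triangulation of $K\times K$, which is $\iota$-invariant and has $\Delta$ as a full subcomplex. Let $X$ be the union of its simplices that miss $\Delta$, metrized as regular unit simplices. It has $O(N^2)$ simplices and dimension at most $2n$, and $\iota$ acts freely on it.

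Realize $K$ linearly in $\R^{2n+1}$, with vertices at the first integer points of the moment curve. The {\em height} of a rational number is the larger of the absolute values of its numerator and denominator. A PL map on $K$ or $K\times K$ has {\em complexity} at most $H$ if it is linear on a triangulation with at most $H$ simplices, and all coordinates of the vertices and of their images are rationals of height at most $H$. We always take $H\geq2$.

\begin{theorem}\label{HW}\sl
Let $2d\geq3(n+1)$. Suppose that there is an equivariant map $X\to S^{d-1}$ which is $L$-Lipschitz on each simplex, where $L\geq1$. Then $K$ has a PL embedding in $\R^d$ of complexity $(2LN)^{O(1)}$.
\end{theorem}

Call a map $F$ on $K\times K$ {\em odd} if $F\iota=-F$, and {\em isovariant} if in addition $F^{-1}(0)=\Delta$. For a map $f$ on $K$ put $\delta f(x,y)=f(x)-f(y)$, so that $f$ is injective exactly when $\delta f$ is isovariant. We will change the coordinates of an isovariant map, one at a time, into functions of the form $\delta f$. There are only $d$ steps, and each has polynomial cost. Let $\pi(x,y)=x$.

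\begin{lemma}\label{subdiv}\sl
Suppose we are given $H$ convex polytopes, each spanned by a bounded number of points of height at most $H$, whose union is $K$ or $K\times K$. Then this union has a triangulation with $H^{O(1)}$ simplices and vertices of height $H^{O(1)}$ in which each polytope is a subcomplex. For $K\times K$ it can be taken $\iota$-invariant, with $\Delta$ a full subcomplex.
\end{lemma}

{\em Proof.} Each polytope is cut out by a bounded number of hyperplanes of height $H^{O(1)}$. For $K\times K$, add their images under $\iota$ and the hyperplanes $x_i=y_i$. The ambient dimension is bounded, so this arrangement has $H^{O(1)}$ cells. In each bounded cell choose, equivariantly, the barycenter of a maximal affinely independent set of its vertices. Take the derived subdivision at these points. \qed

\begin{lemma}\label{gp}\sl
Let $2d\geq3(n+1)$. Let $\mathcal S$ be a triangulation of $K$, and let $\mathcal T$ be an $\iota$-invariant triangulation of $K\times K$ that refines $\mathcal S\times\mathcal S$ and has $\Delta$ as a full subcomplex. Let $\mathcal O$ be the space of odd $\mathcal T$-linear functions, and let $\mathcal H\subset\mathcal O$ consist of the functions $\delta f$ with $f$ linear on $\mathcal S$. Let $a+b=d-1$. Then for all $G\in\mathcal H^a\times\mathcal O^b$ outside a semialgebraic set of positive codimension, $\pi$ is injective on the closure $Z$ of $G^{-1}(0)\smallsetminus\Delta$.
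\end{lemma}

{\em Proof.} Identify points of $K$ with their vectors of barycentric coordinates in $\mathcal S$, and identify $\Delta$ with $K$. Let $W$ be the union of the simplices of $\mathcal T$ that miss $\Delta$. Each simplex of $\mathcal T$ is a join $\alpha_0*\alpha_1$ with $\alpha_0\subset\Delta$ and $\alpha_1\subset W$. If $\alpha_1\neq\emptyset$, its points have the form $z=(x,y)=(1-s)p+sw$ with $p\in\alpha_0$ and $w=(w_1,w_2)\in\alpha_1$. Here $p$ is omitted if $s=1$. Then
$$G(z)=sG(w),\qquad x-y=s(w_1-w_2),$$
and $Z$ consists of the points that can be written in this way with $G(w)=0$. The pair $(s,w)$ is determined by $z$ when $s>0$.

Call $(w,w')\in W\times W$ {\em bad} if there are distinct points
$$z=(x,y)=(1-s)p+sw,\qquad z'=(x,y')=(1-t)p'+tw'$$
of this form with $s>0$. Injectivity fails exactly when $G(w)=G(w')=0$ for some bad pair. The bad pairs form a semialgebraic set that does not depend on $G$. We divide it into pieces. On each piece we either exclude a solution directly, or show that its dimension is less than the number of independent linear conditions that $G(w)=G(w')=0$ puts on $G$. Let $e_w$ denote evaluation at $w$. It is non-zero on $\mathcal H$.

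{\em Case 1: $e_w$ and $e_{w'}$ are independent on $\mathcal H$.} If $t>0$, the pair is determined by $(x,y,y')$. If $t=0$, it is determined by $y$ and $(p',w')$, and the latter ranges over a set of dimension at most $2n-1$. So the dimension is at most $3n$, while there are $2d-2>3n$ conditions.

In the remaining cases $x-y=\mu(w_1'-w_2')$ for some $\mu\neq0$. We claim that $x$ and $y$ lie in a common simplex $\rho$ of $\mathcal S$. If $t>0$, then $x,y,y'$ are distinct and collinear, and the support of the middle one contains the supports of the other two. If $t=0$, then $x=p'$ shares a simplex with $w_1'$ and shares a simplex with $w_2'$. The claim then follows from $y+\mu w_1'=x+\mu w_2'$ if $\mu>0$, and from $y+|\mu|w_2'=x+|\mu|w_1'$ if $\mu<0$.

If $a\geq n$, the first $a$ coordinates of a generic $G$ come from a map $K\to\R^a$ that is injective on each simplex of $\mathcal S$. Then $G(z)\neq0$ and we are done. So assume $a\leq n-1$.

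{\em Case 2: $e_w$ and $e_{w'}$ are dependent on $\mathcal H$ but not on $\mathcal O$.} The pair is determined by a collinear triple in a simplex if $t>0$, and by $(p',w',\mu)$ if $t=0$. So the dimension is at most $2n+1$. There are $a+2b=2d-2-a\geq2n+2$ conditions.

{\em Case 3: $e_w$ and $e_{w'}$ are dependent on $\mathcal O$.} No simplex of $W$ contains both a vertex and its image under $\iota$. Comparing barycentric coordinates in $\mathcal T$ therefore gives $w'=w$ or $w'=\iota w$. There are $d-1$ conditions, and we must bound the dimension of the set of possible $w$.

Fix $\rho$ and the carriers $\alpha_0,\beta_0,\alpha_1$ of $p,p',w$. Then $\alpha_0*\alpha_1\subset\rho\times\rho$. Let $k=\dim\alpha_1$, and let $a_0,b_0$ be the numbers of vertices of $\alpha_0,\beta_0$. Since $\beta_0$ spans a simplex with $\alpha_1$ or $\iota\alpha_1$, we have $b_0\leq2n-k$. Let $A$ be the linear span of $\alpha_0\cup\beta_0\subset K$. The equation
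$$(1-s)p+sw_1=(1-t)p'+tw_1'$$
shows that $w_1-\lambda w_2\in A$ for some real $\lambda$. Indeed, if $w'=\iota w$ take $\lambda=t/s$. If $w'=w$, then $s\neq t$ because $y\neq y'$, and we take $\lambda=0$.

The linear span of $\rho\times\rho$ consists of the pairs $(v_1,v_2)$ supported on $\rho$ with equal coordinate sums. On it the map $(v_1,v_2)\mapsto v_1-\lambda v_2$ has a kernel of dimension at most $n$ if $\lambda\neq1$, and at most $n+1$ if $\lambda=1$. For $\lambda\neq1$ the preimage of $A$ thus has dimension at most $n+a_0+b_0$. It contains the $a_0$-dimensional span of $\alpha_0$, which meets the span of $\alpha_1$ only in $0$. Hence it meets the simplex $\alpha_1$ in dimension at most $n+b_0-1$. For $\lambda=1$ the bound is $n+b_0$. Letting $\lambda$ vary, the possible $w$ form a set of dimension at most $n+b_0\leq3n-k$. This dimension is also at most $k$, so it is at most $3n/2<d-1$. \qed

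\medskip
{\em Proof of theorem \ref{HW}.} Cut each simplex of $X$ along the hyperplanes where a barycentric coordinate is a multiple of $1/j$, for a large enough integer $j=O(L)$, and subdivide barycentrically. Round the values of the given map at the vertices, equivariantly, to rational vectors with a fixed bounded denominator. The linear extension does not vanish on $X$. Extend it linearly over joins, with value $0$ on $\Delta$. This is an isovariant map $K\times K\to\R^d$ of complexity $(2LN)^{O(1)}$.

Suppose inductively that
$$F=(\delta f_1,\dots,\delta f_{i-1},F_i,\dots,F_d)$$
is isovariant, and that $F$ and the $f_j$ have complexity at most $H\geq N$. By lemma \ref{subdiv} there are $\mathcal S$ and $\mathcal T$ as in lemma \ref{gp}, of size and height $H^{O(1)}$, on which the $f_j$ and $F$ are linear. A simplex that misses the origin and has vertices of height $H^{O(1)}$ is at distance at least $H^{-O(1)}$ from it. Hence $|F|\geq H^{-O(1)}$ on $W$. So $F$ remains isovariant when the vertex values of the $f_j$ and, equivariantly, of the $F_j$ are changed by at most some $\epsilon=H^{-O(1)}$.

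Let $G$ consist of all coordinates of $F$ except the $i$-th. We can make $G$ satisfy the conclusion of lemma \ref{gp} at polynomial cost. Indeed, $Z$ is the union of those polytopes $Z_\alpha=\alpha\cap G^{-1}(0)$, $\alpha\in\mathcal T$, that are not contained in $\Delta$. For a given pair of simplices, failure of injectivity on these polytopes is described by a first order formula of bounded length in a bounded number of vertex values. By quantifier elimination and lemma \ref{gp}, it implies the vanishing of a non-zero polynomial of bounded degree. The product of these polynomials over all pairs has degree $H^{O(1)}$. It therefore cannot vanish on a grid with more than that many points in each coordinate. Choose the perturbation from such a grid of width $\epsilon$.

Now $\pi$ is injective on $Z$, and we define
$$f_i(x)=\tfrac12F_i(x,y)\qquad\text{for }(x,y)\in Z.$$
This function is linear on each of the polytopes $\pi(Z_\alpha)$. Triangulate $K$ by lemma \ref{subdiv} so that they are subcomplexes. Extend $f_i$ linearly, giving it the value $0$ at the vertices outside $\pi(Z)$. Since $Z$ is $\iota$-invariant and $F_i$ is odd, $\delta f_i=F_i$ on $Z$. Off the diagonal, $F_i$ is non-zero wherever $G$ vanishes. So replacing $F_i$ by $\delta f_i$ leaves $F$ isovariant.

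Each new coordinate or value was computed from a bounded number of old ones by a bounded number of arithmetic operations, so the new complexity is $H^{O(1)}$. After $d$ steps $F=\delta f$, and $f=(f_1,\dots,f_d)$ is the required embedding. \qed

\section{An upper bound in the metastable range.}\label{sec:upper}

Put $m=d-1$. In the range of theorem \ref{main} we have $\dim X\leq2n\leq2m-2$. An embedding $f$ of $K$ gives the equivariant map $\delta f/|\delta f|\colon X\to S^m$. Part (1) of theorem \ref{main} therefore follows from theorem \ref{HW} and the next proposition.

\begin{proposition}\label{lip}\sl
Let $X$ be a complex of dimension at most $2m-2$ with $\nu$ simplices and a free simplicial involution. If there is an equivariant map $X\to S^m$, then there is one that is $e^{O(\nu)}$-Lipschitz on each simplex.
\end{proposition}

We use the following case of \cite[Theorem B]{CDMW}. For $k\leq2m-2$ and $L\geq1$, a null-homotopic $L$-Lipschitz map from the boundary of a $k$-simplex to $S^m$ has an $O(L)$-Lipschitz extension over the simplex. We also use Serre's theorem that $\pi_k(S^m)$ is finite for $m<k\leq2m-2$. Let $\kappa$ be the product of the orders of these groups.

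\medskip
{\em Proof.} All maps, homotopies and cochains below are equivariant. Extending over one skeleton at a time gives an $O(1)$-Lipschitz map $g_0\colon X^{(m)}\to S^m$. Its obstruction cocycle has bounded entries. Homotope the given map $g$ to agree with $g_0$ on $X^{(m-1)}$, and let $c$ be the difference cochain of $g$ and $g_0$. Since $g$ extends over $X$, the coboundary $\delta c$ is the obstruction cocycle of $g_0$ up to sign, so it has bounded entries.

{\em Step 1: there is an integral cocycle $z$ such that $c'=c-\kappa z$ has entries of size $e^{O(\nu)}$.} In each row of the matrix of $\delta$ the absolute values sum to at most $m+2$. So every minor is at most $(m+2)^\nu$ in absolute value. Choose a maximal nonsingular square submatrix, with column set $J$ and determinant $D$. For each column $j\notin J$, Cramer's rule gives an integral cocycle whose $j$-th entry is $D$ and whose other entries outside $J$ are zero. Subtracting multiples of $\kappa$ times these cocycles, we make the entries of $c'$ outside $J$ at most $\kappa|D|$ in size. The remaining entries are determined by $\delta c'=\delta c$, and are $e^{O(\nu)}$ by Cramer's rule.

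{\em Step 2: $c'$ is the difference cochain of $g_0$ and some map $g'$ defined on all of $X$.} This is a standard stable range argument. Regard maps as sections of the bundle $E=X\times_{\Z/2}S^m$ over $B=X/(\Z/2)$, and use $g$ as the base point in each fiber. Let $E'\supset E$ be the bundle with fibers $\Omega\Sigma S^m$. Its sections can be multiplied, and difference and obstruction cochains are additive under this product. By Freudenthal's theorem the pair $(\Omega\Sigma S^m,S^m)$ is $(2m-1)$-connected.

Take a section of $E'$ over $B^{(m)}$ that equals $g$ over $B^{(m-1)}$ and has difference cochain $-z$ with $g$. It extends over $B^{(m+1)}$ because $\delta z=0$. If a section is defined over $B^{(k)}$, where $m<k<\dim B$, then its $|\pi_k(S^m)|$-th power has zero obstruction cochain and extends over $B^{(k+1)}$. Taking successive powers, we obtain a section over $B$ with difference cochain $-\kappa z$. Deform it into $E$ relative to $B^{(m-1)}$. This is $g'$.

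{\em Step 3: $g'$ is homotopic to an $e^{O(\nu)}$-Lipschitz map.} One can add a class $\gamma\in\pi_k(S^m)$ to a map of a $k$-simplex by collapsing a central subsimplex and inserting a representative of $\gamma$. The new Lipschitz constant is at most a constant times the larger of those of the map and of the representative. On an $m$-simplex $\sigma$, the map $g'$ is homotopic relative to the boundary to $g_0$ with a map of degree $c'(\sigma)$ added. So we may assume that $g'$ is $e^{O(\nu)}$-Lipschitz on $X^{(m)}$.

Suppose $g'$ is $L$-Lipschitz on $X^{(k-1)}$, where $k>m$. On the boundary of each $k$-simplex it is null-homotopic, so it has an $O(L)$-Lipschitz extension. This extension differs from $g'$ by an element of the finite group $\pi_k(S^m)$, and we correct it by adding one of a fixed finite list of representatives. By homotopy extension, $g'$ is now homotopic to a map that is $O(L)$-Lipschitz on $X^{(k)}$. The number of values of $k$ is bounded. \qed

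\section{$n$-complexes in $\R^{2n}$ with large linking numbers.}\label{sec:lower}

\begin{theorem}\label{example}\sl
For $n\geq3$ and $k\geq1$ there is an $n$-complex $K_k$ that PL embeds in $\R^{2n}$ and has $O(k)$ simplices, with a bounded number at each vertex. It contains an $(n-1)$-sphere and a disjoint $n$-sphere, each with $O(1)$ simplices, whose linking number is at least $2^{k^2}$ in absolute value in every topological embedding in $\R^{2n}$.
\end{theorem}

{\em Proof.} The complex is assembled from $Y=Y_{n-1,n}$, which is the $n$-skeleton of the $(2n+2)$-simplex, and two further complexes $A$ and $B$.

To build $A$, take three $n$-discs $s,t,r$ with a common boundary and a fourth $n$-disc $w$. Remove a small open disc from each of $s$ and $t$. Join the boundary of the hole in $t$ to $\partial w$ by a cylinder. Join the boundary of the hole in $s$ to $\partial w$ by the telescope of \cite{FK}, a chain of $k$ mapping cylinders of the two-fold branched cover $S^{n-1}\to S^{n-1}$, ending at $\partial w$. The oriented $n$-simplices of each of the four discs represent a single class in $H^n(A)$, which we denote by the same letter. The class doubles from each stage of the telescope to the next. So with suitable orientations $s$ and $t$ generate $H^n(A)$, and
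\begin{equation}\label{classes}
r=s+t,\qquad w=2^ks+t.
\end{equation}
Dually, there are $n$-cycles $\alpha$ and $\alpha'$ whose multiplicities on $(s,t,r,w)$ are $(1,0,1,2^k)$ and $(0,1,1,1)$. The cycle $\alpha'$ is a sphere.

Let $\sigma$ be an $n$-simplex. The complex $B\subset\sigma\times\R$ is the union of the {\em walls} $W_j=\sigma\times\{j\}$, $0\leq j\leq2k$, and the {\em sides} $X_j=\partial\sigma\times[j-1,j]$, $1\leq j\leq2k$. Let $\beta_j$ be the sphere $W_{j-1}\cup X_j\cup W_j$. In $H^n(B)$,
\begin{equation}\label{walls}
W_j=\pm(X_j-X_{j+1}),\qquad\text{where } X_0=X_{2k+1}=0.
\end{equation}

Attach $A$ and $B$ to $Y$ by connected sums, of $t$ with $T$ and of $W_{2k}$ with $\tau$. Then {\em pinch} the following pairs, that is, identify an interior vertex of one with an interior vertex of the other:
$$\begin{array}{lll}
j\text{ odd:}& X_j\text{ with }r,& W_j\text{ with }s;\\
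j\text{ even:}& X_j\text{ with }w,& W_j\text{ with }t\quad(j<2k).
\end{array}$$
We use distinct, pairwise non-adjacent vertices. To have enough of them, triangulate the four discs as capped tubes of length $O(k)$. The result is $K_k$. It has $O(k)$ simplices, with a bounded number at each vertex. The relations (\ref{classes}) and (\ref{walls}) persist in $H^n(K_k)$.

{\em $K_k$ embeds.} For $n\geq3$ it suffices to show that the van Kampen obstruction vanishes \cite[Theorem 3]{FKT}. The top cohomology group $\mathcal G$ of the simplicial deleted product is the quotient of $H^n(K_k)\otimes H^n(K_k)$ by the classes $\rho\otimes\rho'$ of $n$-simplices with a common vertex. Given a generic map to $\R^{2n}$, order each pair of disjoint $n$-simplices and let $\theta\in\mathcal G$ be the sum of the classes $\rho\otimes\rho'$, weighted by their intersection numbers. The van Kampen cocycle is the symmetrization of this cochain, so it is enough to find a map with $\theta=0$.

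Map $Y$ as in lemma \ref{SS}(b). Map $A$ generically into a small ball, embed $B$ in another, and form the connected sums along thin tubes. Then drag each vertex that is to be pinched to its partner along a generic arc. This last step affects only pairs of simplices that are adjacent in $K_k$. Thus $\theta$ is the sum of $\pm t\otimes W_{2k}$, from the double point of $Y$, and terms from pairs of simplices of $A$. The latter vanish in $\mathcal G$, because the generators $s$ and $t$ are represented by adjacent simplices.

We show by induction that $s\otimes X_j=t\otimes X_j=0$ in $\mathcal G$. If $j$ is odd, the pinch on $W_{j-1}$ gives $t\otimes X_j=0$, and the pinch on $X_j$ gives $(s+t)\otimes X_j=0$. If $j$ is even, they give $s\otimes X_j=0$ and $(2^ks+t)\otimes X_j=0$. Hence $t\otimes W_{2k}=\pm t\otimes X_{2k}=0$, and $\theta=0$.

{\em The linking number.} Consider any embedding of $K_k$ in $\R^{2n}$. At each pinch point two $n$-discs meet in an isolated point, so they have an integer local intersection number. Call it $y_j$ for the pinch on $X_j$ and $z_j$ for the pinch on $W_j$.

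The connected sums turn $\alpha'$ into a disc $T\#\alpha'$ with boundary $\partial T$, and $\beta_{2k}$ into a sphere $S\#\beta_{2k}$. Replacing $\tau$ by $\tau\#\beta_{2k}$ gives a copy of $Y^\circ$ in $K_k$. The disc $T\#\alpha'$ meets $S\#\beta_{2k}$ only at the pinch on $X_{2k}$. By lemma \ref{SS}(a), $y_{2k}$ is odd.

Two $n$-cycles in $\R^{2n}$ have intersection number zero. Apply this to $\alpha$ and $\beta_j$, using $S\#\beta_{2k}$ when $j=2k$. These cycles meet only at pinch points, and we get
$$|z_j|=|y_j|\quad(j\text{ odd}),\qquad |z_{j-1}|=2^k|y_j|\quad(j\text{ even}).$$
Next complete $T\#\alpha'$ to a cycle by adding the cone on $\partial T$ from a vertex of $Y$ outside $T$. Intersecting it with $\beta_j$, $j<2k$, gives
$$|z_{j-1}|=|y_j|\quad(j\text{ odd}),\qquad |z_j|=|y_j|\quad(j\text{ even}).$$
Going down from $j=2k$ to $j=1$, we gain a factor $2^k$ at each of the $k$ even values of $j$. Therefore
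$$|z_0|=2^{k^2}|y_{2k}|\geq2^{k^2}.$$
Up to sign, $z_0$ is the linking number of $\beta_1$ with the boundary of the star in $t$ of the vertex pinched to $W_0$. \qed

\medskip
{\em Proof of theorem \ref{main}(2).} The hypotheses imply $d\geq6$. If $d=2h$, then $3\leq h\leq n$. By (\ref{lkbound}), the $h$-dimensional complex of theorem \ref{example} has $\rc(K_k,d)\geq2^{k^2/2}$, and it has $O(k)$ simplices.

If $d=2h+1$, then $3\leq h\leq n-1$, and we take the suspension of this complex, as in \cite{FK}. It embeds in $\R^d$. In any PL embedding, a small sphere around a suspension point cuts out a copy of $K_k$ in $S^{2h}$. The linking number of the two spheres in this copy equals, up to sign, that of the $(h-1)$-sphere with the suspension of $\beta_1$ in $\R^d$. So (\ref{lkbound}) applies again. \qed

\medskip
{\em Proof of corollary \ref{metric}.} Theorem \ref{HW} and proposition \ref{lip} give an embedding $f$ of complexity $H=e^{O(N^2)}$. Its image has diameter $H^{O(1)}$, and the images of disjoint simplices are at distance at least $H^{-O(1)}$. This bounds the PL thickness from below. Triangulate $K\times K$ as in section \ref{sec:HW}. At a point $(x,y)=(1-s)p+sw$, both $x-y$ and $f(x)-f(y)$ are $s$ times their values at $w\in W$. Those values have lengths between $H^{-O(1)}$ and $H^{O(1)}$, so $f$ has distortion $H^{O(1)}$.

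Conversely, a linear embedding of thickness $\epsilon$ in the unit ball has $O(\epsilon^{-d})$ vertices, so $\rc(K,d)\leq(2/\epsilon)^{O(1)}$. If $f$ has bi-Lipschitz distortion $L$, then $\delta f/|\delta f|$ is $O(L)$-Lipschitz on $X$, because $|x-y|$ is bounded below on $X$ by a positive constant. So $\rc(K,d)\leq(2LN)^{O(1)}$ by theorem \ref{HW}. Now apply theorem \ref{main}(2). \qed

\medskip
Table \ref{tab} collects the results for $d\geq5$.

\begin{table}[h]
\begin{tabular}{c|l}
dimensions & $\RC_{n,d}(N)$\\ \hline
$d>2n$ & at most $N$\\
$3(n+1)/2\leq d\leq2n$ & $e^{\Theta(N^2)}$\\
$d<3(n+1)/2$ & at least $e^{e^{cN}}$; no recursive bound, by \cite{OAI}
\end{tabular}
\medskip
\caption{Refinement complexity of $n$-complexes in $\R^d$, $d\geq5$.}\label{tab}
\end{table}

{\bf Remarks.} 1. The thickness studied in \cite{FK} concerns embeddings that are smooth on each simplex and includes a condition on normal bundles. Section 4 of \cite{FK} bounds linking numbers by a power of its reciprocal. With theorem \ref{example}, this shows that any such embedding of $K_k$ has thickness at most $e^{-ck^2}$ for large $k$. We have not proved a matching existence result for that notion.

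2. We obtain nothing new for $d\leq4$. For $2$-complexes in $\R^4$ the van Kampen obstruction is incomplete \cite{FKT}, and the surfaces used in section \ref{sec:outside} cannot be separated by general position. We do not know whether $\RC_{2,4}$ has a recursive bound.

\end{document}
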